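\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\E}{{\mathbb E}_{g}}
\newcommand{\PP}{{\mathbb P}_{g}}
\newcommand{\ep}{\varepsilon}
\newcommand{\one}{{\bf 1}}
\newcommand{\sect}[1]{\vspace{2ex}\begin{center}{\bf #1}\end{center}}

\begin{document}

\begin{center}
{\large {\bf Mumford forms of large genus, and the growth}}
\vspace{1ex}

{\large {\bf of the bosonic string partition function}}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\sect{Abstract}

We find the asymptotics, as $g \to \infty$, of the integral of the bosonic string measure over the surfaces of genus $g$ with systole at least $\ep$. It grows like $\beta^{g}\,\Gamma(2g+21/2)$, and its dependence on $\ep$ is given by an integral of the reciprocal of Ramanujan's Delta function. This sharpens the estimate of Gross--Periwal to an asymptotic formula, with the $(2g)!$ growth predicted by Shenker. The proof shows that the normalized norms of all Mumford forms converge to random infinite products, with all real moments when the systole is bounded below.

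\sect{1. Introduction}

For $g \geq 3$, let ${\mathfrak M}_{g}$ be the moduli space of compact Riemann surfaces of genus $g$, and $\lambda_{k}$ be the determinant of the bundle of holomorphic $k$-forms. Put $d_{k} = 6k^{2}-6k+1$. The {\it Mumford form} [Mu] is the isomorphism
$$
\mu_{g;k} : \lambda_{k} \stackrel{\sim}{\rightarrow} \lambda_{1}^{\otimes d_{k}}
$$
defined over ${\mathbb Z}$. Ichikawa [I], building on work of Zograf and McIntyre--Takhtajan [MT], expressed it up to sign as an infinite product over a Schottky group. The model for his formula is Ramanujan's function, which we write as
$$
\Delta(x) = e^{-x} \prod_{m=1}^{\infty} \left( 1 - e^{-mx} \right)^{24} \quad (x>0).
$$

Much of the interest in such formulas comes from string theory. Take bases $\{\omega_{i}\}$ and $\{\varphi_{j}\}$ of holomorphic $1$-forms and $2$-forms such that $\mu_{g;2}(\bigwedge \varphi_{j}) = (\bigwedge \omega_{i})^{\otimes 13}$, and regard the $\varphi_{j}$ as cotangent vectors to ${\mathfrak M}_{g}$. By Belavin--Knizhnik [BK] and Beilinson--Manin [BM], Polyakov's measure for the bosonic string in $26$ dimensions is
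$$
d\Pi_{g} = \frac{|\varphi_{1} \wedge \cdots \wedge \varphi_{3g-3}|^{2}}{\det \left( \langle \omega_{i}, \omega_{j} \rangle \right)^{13}}.
$$
Its total mass is infinite because of the pole along the boundary. Following Gross--Periwal [GP], we therefore consider
$$
\Pi_{g}(\ep) = \int_{{\mathfrak M}_{g}^{\ep}} d\Pi_{g},
$$
where ${\mathfrak M}_{g}^{\ep}$ consists of the hyperbolic surfaces with no closed geodesic shorter than $\ep$. Gross--Periwal gave a lower bound of the order of $g!$, and Shenker [Sh] argued that the true order in closed string theories is $(2g)!$, both up to exponential factors. Our main result is an asymptotic formula. Denote by $\gamma_{0}$ Euler's constant.
\vspace{2ex}

{\bf Theorem} (cf. Theorems 7.1 and 7.2).
\begin{it}
There are absolute constants $c, \beta > 0$ such that for every $\ep > 0$,
$$
\Pi_{g}(\ep) \sim c \cdot A(\ep) \cdot \beta^{g} \, \Gamma \left( 2g + \frac{21}{2} \right) \quad (g \to \infty),
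$$
where
$$
A(\ep) = \lim_{T \to \infty} \left( e^{\gamma_{0}} T \right)^{-13}
\exp \left( \int_{\ep}^{T} \frac{dx}{2x \Delta(x)} - \int_{0}^{T} \frac{\cosh x - 1}{x} dx \right).
$$
For a surface chosen from ${\mathfrak M}_{g}^{\ep}$ according to $d\Pi_{g}$, the lengths of primitive closed geodesics converge to the Poisson process on $[\ep, \infty)$ with intensity $dx/(2x\Delta(x))$.
\end{it}
\vspace{2ex}

Thus the genus $1$ Mumford form reappears at $g = \infty$. The integral of $dx/(2x\Delta(x))$ is the annulus amplitude of a D-instanton, so the formula has the shape suggested by Polchinski's account [P] of Shenker's prediction. This interpretation is not used in the proof. The cutoff cannot be removed, since $A(\ep) \to \infty$ as $\ep \to 0$. We do not evaluate $c$ and $\beta$, which depend on the normalization of the inner products.

The theorem is deduced from a product formula which holds for every $k$. Let ${\mathcal X}$ be the Poisson process on $(0,\infty)$ with intensity
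$$
d\nu = \frac{\cosh x - 1}{x} dx, \quad \mbox{and put} \quad
\zeta_{s}(x) = \prod_{m=0}^{\infty} \left( 1 - e^{-(s+m)x} \right)^{2}.
$$

{\bf Theorem} (cf. Theorem 6.1 and Corollary 6.2).
\begin{it}
For each $k>1$ there are constants $a_{k}, b_{k} > 0$ such that, under the Weil--Petersson probability measure, the norm of $\mu_{g;k}$ for the $L^{2}$-metrics satisfies
$$
a_{k} b_{k}^{g} (g-1)^{d_{k}} \| \mu_{g;k} \|^{2} \ \longrightarrow \
\lim_{T \to \infty} \left( e^{\gamma_{0}} T \right)^{d_{k}}
\prod_{x \in {\mathcal X}, \, x \leq T} \frac{\zeta_{1}(x)^{d_{k}}}{\zeta_{k}(x)}
$$
in law. After restriction to ${\mathfrak M}_{g}^{\ep}$, all real moments converge.
\end{it}
\vspace{2ex}

The norm of $\mu_{g;k}$ is a ratio of determinants of Laplacians. Naud [N] proved a law of large numbers for the logarithm of the scalar determinant divided by the area, and He--Wu [HW] studied its averages. For the string measure one needs the determinant itself up to a factor $1+o(1)$, together with its negative moments.

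The Poisson limit for geodesics of bounded length is due to Mirzakhani--Petri [MP], and the asymptotics of the volume to Mirzakhani--Zograf [MZ]. Our task is to control exponential moments of sums over geodesics much longer than $\log g$. As in Wu--Xue [WX] and Anantharaman--Monk [AM], we sort geodesics by the subsurfaces which they fill. The key point is Proposition 4.1, a variant of the counting theorem of [WX] which loses nothing in the exponent of the boundary length and is uniform in the topology. It allows us to treat $g/(\log g)^{C}$ geodesics at once.

\sect{2. Mumford forms and Selberg zeta values}

2.1. \
For $X \in {\mathfrak M}_{g}$, let ${\mathcal P}(X)$ be the set of unoriented primitive closed geodesics, and $\ell_{\gamma}$ be the length of $\gamma$. For a function $v$ on $(0,\infty)$, put
$$
\Sigma(v) = \sum_{\gamma \in {\mathcal P}(X)} v(\ell_{\gamma}).
$$
By [B, Lemma 6.6.4] and the collar theorem, there is an absolute constant $C$ such that
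\begin{equation}
\# \{ \gamma \in {\mathcal P}(X) \mid \ell_{\gamma} \leq R \} \leq C g e^{R}. \tag{2.1}
\end{equation}
The Selberg zeta function is $Z(s) = \prod_{\gamma} \zeta_{s}(\ell_{\gamma})$. We write $Z_{1} = Z'(1)$, and $Z_{k} = Z(k)$ for $k > 1$. Give $\lambda_{k}$ the $L^{2}$-metric of the hyperbolic metric, and let $dX$ be the Weil--Petersson volume element. The following is known.
\vspace{2ex}

{\bf Proposition 2.1.}
\begin{it}
There are positive constants $a_{k}, b_{k}, a, b$ independent of $g$ and $X$ such that
$$
a_{k} b_{k}^{g} (g-1)^{d_{k}} \| \mu_{g;k} \|^{2} = \frac{Z_{1}^{d_{k}}}{Z_{k}} \ \ (k>1), \qquad
d\Pi_{g} = a b^{g} (g-1)^{13} \frac{Z_{2}}{Z_{1}^{13}} \, dX.
$$
\end{it}

{\it Proof.}
Let $D_{k}$ be the regularized determinant of the $\overline{\partial}$-Laplacian on $k$-forms. By [DP, Sa], $\log (D_{k}/Z_{k})$ is an affine function of $g$ alone. The squared Quillen metric on $\lambda_{k}$ is the squared $L^{2}$-metric times $1/D_{k}$ if $k>1$. If $k=1$, the factor is a constant times ${\rm Area}(X)/D_{1}$, where the area $4\pi(g-1)$ comes from $H^{1}(X, \Omega_{X})$. By [D, GS], the logarithm of the Quillen norm of $\mu_{g;k}$ is also an affine function of $g$ alone (see also [I, 2.3]). This gives the first formula. The second follows since the Weil--Petersson metric is a constant multiple of the dual of the $L^{2}$-metric on $2$-forms.
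\ $\square$
\vspace{2ex}

2.2. \
Let $0 = \kappa_{0} < \kappa_{1} \leq \cdots$ be the Laplace eigenvalues of $X$. The Selberg trace formula (cf. [B]) states that
$$
\Theta(t) \stackrel{\rm def}{=} \sum_{j \geq 0} e^{-\kappa_{j} t} = (g-1) H(t) + \Sigma(G_{t}), \quad
G_{t}(x) = \sum_{n=1}^{\infty} \frac{x}{\sinh (nx/2)} \frac{e^{-t/4 - n^{2}x^{2}/4t}}{\sqrt{4 \pi t}},
$$
where $H$ is independent of $X$ and $0 < H(t) \leq e^{-t/4}/t$. Termwise integration gives
\begin{equation}
\int_{0}^{\infty} e^{-s(s-1)t} G_{t}(x) \frac{dt}{t} = - \log \zeta_{s}(x) \quad (s \geq 1). \tag{2.2}
\end{equation}
For $L \geq 8$, put
$$
w_{L}(x) = \int_{0}^{L} G_{t}(x) \frac{dt}{t}, \qquad
E_{L} = \int_{L}^{\infty} \left( \Theta(t) - 1 \right) \frac{dt}{t} \geq 0.
$$

{\bf Proposition 2.2.}
\begin{it}

{\rm (1)} As $L \to \infty$, $w_{L} \to - \log \zeta_{1}$ locally uniformly. We have $w_{L}(x) \leq C_{\ep} e^{-(1+1/L)x}$ for $x \geq \ep$, and $w_{L}(x) \geq e^{-x}$ for $x \leq L/2$.

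{\rm (2)} For $1 \leq T \leq L$, $\int_{T}^{\infty} w_{L} \, d\nu = \log (L/T) + O ( e^{-T} + L^{-1/2} )$.

{\rm (3)} $- \log Z_{1} = \Sigma(w_{L}) - \log L - \gamma_{0} + E_{L} + O ( g e^{-L/4} )$.
\end{it}
\vspace{2ex}

{\it Proof.}
The limit and the upper bound in (1) follow from (2.2) with $s=1$ and $s = 1+1/L$. The term $n=1$ of $w_{L}(x)$ equals
$$
\frac{2 e^{-x}}{1-e^{-x}} F_{L}(x); \quad
F_{L}(x) = \int_{0}^{L} \frac{x \, e^{-(t-x)^{2}/4t}}{\sqrt{4 \pi t^{3}}} dt,
$$
and the other terms sum to $O(e^{-2x})$ for $x \geq 1$. The last integrand is a probability density in $t$ with mean $x$ and variance $2x$. Hence by Chebyshev's inequality,
$$
\left| F_{L}(x) - \one_{x \leq L} \right| \leq \min \left\{ 1, \, 2x/(x-L)^{2} \right\}.
$$
This gives the lower bound in (1). Since $2e^{-x}(1-e^{-x})^{-1} d\nu = (1-e^{-x}) dx/x$, it also gives (2).

For (3), sum (2.2) over ${\mathcal P}(X)$, put $z = s(s-1)$, and let $z \downarrow 0$ using $\int_{L}^{\infty} e^{-zt} dt/t = - \log (zL) - \gamma_{0} + o(1)$.
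\ $\square$
\vspace{2ex}

2.3. \
From now on, $\ep>0$ is fixed, $g$ is sufficiently large, and
$$
L = (\log g)^{12}, \quad s = 1 + 1/L, \quad M = 2g-2.
$$
We denote by $\PP$ and $\E$ the Weil--Petersson probability and expectation, and by $\one_{\ep}$ the characteristic function of ${\mathfrak M}_{g}^{\ep}$. In Sections 3--6, $c$ and $C$ are positive constants which may change from line to line. They may depend on $\ep$ and on the parameters $K, p$ below, but not on $g$.

\sect{3. Weil--Petersson volumes}

3.1. \
Let $V_{h,n}(x_{1},..., x_{n})$ be the volume of the moduli space of hyperbolic surfaces of genus $h$ with geodesic boundaries of lengths $x_{j}$, with the convention $V_{1,1}(x) = (x^{2}+4\pi^{2})/48$. Put $V_{h,n} = V_{h,n}(0)$ and $V_{g} = V_{g,0}$. We call $m = 2h-2+n$ the {\it size} of such a surface.

A {\it decomposition} of $X$ is a set of disjoint simple closed geodesics, and its {\it pieces} are obtained by cutting $X$ along them. A {\it type} is a mapping class group orbit of decompositions whose curves are ordered and oriented. A type with $n$ curves is determined by the partition of their $2n$ sides among the pieces and by the sizes of the pieces. We use the following results.

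\begin{itemize}

\item[(V1)]
([Mi1]) For a type $\tau$ and a function $f \geq 0$ of the lengths, the expectation of the sum of $f$ over the decompositions of type $\tau$ is
$$
\frac{1}{V_{g}} \int f(x) \prod_{i} V_{h_{i},n_{i}} ( x^{(i)} ) \prod_{j=1}^{n} x_{j} dx_{j},
$$
where $x^{(i)}$ lists the boundary lengths of the $i$th piece.

\item[(V2)]
([Mi2, Lemma 3.2]) $V_{h,n}(x)$ is a polynomial of degree $\leq 3m$ whose coefficients lie between $0$ and those of $V_{h,n} \prod_{j} \sinh (x_{j}/2)/(x_{j}/2)$. Furthermore, $V_{h,n} \leq V_{h+1,n-2}$ for $n \geq 4$.

\item[(V3)]
([MZ]) There is a constant $c_{0}>0$ such that for fixed $n$,
$$
V_{h,n} = c_{0} \, h^{-1/2} (4\pi^{2})^{m-1} (m-1)! \left( 1 + O(1/h) \right).
$$

\item[(V4)]
([NWX]) $\displaystyle V_{g-1,2}(x,x) \geq \left( 1 - \frac{Cx^{2}}{g} \right) \left( \frac{\sinh (x/2)}{x/2} \right)^{2} V_{g-1,2}$.

\item[(V5)]
([MP]) Under $\PP$, the lengths $\ell_{\gamma}$ $(\gamma \in {\mathcal P}(X))$ converge in law to ${\mathcal X}$ on every interval $(0,T]$.

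\end{itemize}

By (V2) and (V3), there is a constant $C_{0}$ such that for all $h$ and $n$,
$$
V_{h,n} \leq W_{m} \stackrel{\rm def}{=} C_{0} (4\pi^{2})^{m} m! \, m^{-3/2},
$$
and $V_{g} \geq c W_{M}$. Since $V_{h,n}(x) \leq (2L)^{3m} V_{h,n}(x/2L)$, we have the two bounds
\begin{equation}
V_{h,n}(x) \leq W_{m} \prod_{j} \frac{\sinh (x_{j}/2)}{x_{j}/2}, \qquad
V_{h,n}(x) \leq (2L)^{3m} W_{m} \prod_{j} e^{x_{j}/4L}. \tag{3.1}
\end{equation}

3.2. \
For a type $\tau$ with $n(\tau) \geq 1$ curves and pieces of sizes $m_{i}$, put
$$
W(\tau) = \frac{1}{V_{g}} \prod_{i} W_{m_{i}}, \qquad m(\tau) = M - \max_{i} m_{i}.
$$
When $m(\tau) < M/2$, we call a curve {\it free} if both of its sides belong to the largest piece.
\vspace{2ex}

{\bf Proposition 3.1.}
\begin{it}

{\rm (1)} For $1 \leq m < M/2$, the sum of $W(\tau)/n(\tau)!$ over the types with $m(\tau) = m$ and without free curves is at most $(Cm/g)^{m}$.

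{\rm (2)} The sum of $W(\tau)$ over the types with $n(\tau) = n$ and $m(\tau) = m$ is at most $(Cg)^{5n} 2^{-m}$.

{\rm (3)} The sum of $W(\tau)/n!$ over the types with $n(\tau) = n$ is at most $g^{3/2} (Cg/n)^{n} n^{-n/3}$.
\end{it}
\vspace{2ex}

{\it Proof.}
Let $n_{i}$ be the number of sides belonging to the $i$th piece, so that $n_{i} \leq m_{i}+2 \leq 3m_{i}$.

(1) Number the pieces $0,..., q$, where $0$ is the largest. As there is no free curve, $n_{0} \leq n \leq 3m$, and $n - n_{0} \leq \sum_{i \geq 1} n_{i}/2$. There are at most $C^{m}$ choices of $n$, $q$ and $(m_{i}, n_{i})_{i}$, and each contributes at most
$$
\left( \frac{C}{g} \right)^{m} \frac{(2n)!}{n! \, n_{0}! \, q!} \prod_{i=1}^{q} \frac{m_{i}!}{n_{i}!}.
$$
We have
$$
\frac{(2n)!}{n! \, n_{0}!} \leq C^{m} m^{n-n_{0}}, \quad \frac{1}{q!} \leq e^{m} m^{-q}, \quad
\frac{m_{i}!}{n_{i}!} \leq m^{\max (m_{i}-n_{i}, 0)}.
$$
The assertion follows from $n_{i}/2 - 1 + \max (m_{i}-n_{i}, 0) \leq m_{i}$.

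(2) There are at most $n+1$ pieces, and hence
\begin{equation}
W(\tau) \leq C^{n} g^{3/2} \frac{\prod_{i} m_{i}!}{M!}. \tag{3.2}
\end{equation}
Adding the other pieces one at a time to the largest, and using $\binom{i+j}{j} \geq 2^{j}$ for $j \leq i$, we get $M!/\prod_{i} m_{i}! \geq 2^{m}$. The number of types is at most $(2n)^{2n} M^{n}$, and $n \leq 3g$.

(3) Suppose that there are $q$ pieces, and put $r = \sum_{i} \max (n_{i}-m_{i}, 0)$. Then $r \leq 2q$ and $r \leq 4n/3$, so $r - q \leq 2n/3$. A multinomial coefficient is nondecreasing in each entry. Comparing with the entries $\min (n_{i}, m_{i})$, we obtain
$$
\frac{(2n)!}{\prod_{i} n_{i}!} \leq (2n)^{r} \frac{M!}{\prod_{i} m_{i}!}.
$$
By (3.2), each choice of $q$ and $(m_{i}, n_{i})_{i}$ therefore contributes at most
$$
C^{n} g^{3/2} \frac{(2n)^{r}}{n! \, q!} \leq C^{n} g^{3/2} n^{r-q-n} \leq C^{n} g^{3/2} n^{-n/3}.
$$
The number of choices is at most $4^{n} \sum_{j \leq n} \binom{M}{j} \leq (Cg/n)^{n}$.
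\ $\square$

\sect{4. Filling geodesics}

4.1. \
Let $S$ be a compact connected oriented hyperbolic surface of size $m$ with nonempty geodesic boundary, and ${\mathcal P}(S)$ be the set of primitive closed geodesics in its interior. A finite set $F \subset {\mathcal P}(S)$ {\it fills} $S$ if the complement of its union consists of disks and of annuli adjacent to $\partial S$. Let $v$ be a function satisfying
\begin{equation}
0 \leq v(x) \leq K e^{-sx}, \tag{4.1}
\end{equation}
and put $v(F) = \prod_{\gamma \in F} v(\ell_{\gamma})$ and $v_{S} = \sum_{\gamma \in {\mathcal P}(S)} v(\ell_{\gamma})$.
\vspace{2ex}

{\bf Proposition 4.1.}
\begin{it}
The following hold with $C$ independent of $S$.

{\rm (1)} We have $v_{S} \leq CmL$. If $S$ has no closed geodesic shorter than $\ep$, including those in $\partial S$, then $v_{S} \leq Cm \log L$.

{\rm (2)} For every $k$,
$$
\sum_{F \ {\rm fills} \ S, \ |F| \leq k} v(F) \leq (CL)^{3m} e^{-s \ell(\partial S)/2} \sum_{j=0}^{k} \frac{v_{S}^{j}}{j!}.
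$$
\end{it}

4.2. \
We first describe the thin parts of $S$. Let $\alpha$ be a geodesic arc of length $l < 1/10$ which is perpendicular to $\partial S$ at both ends. It doubles to a simple closed geodesic on the double $DS$, which has genus $m+1$. By the collar theorem [B, Chapter 4], there are at most $3m$ such arcs. They have disjoint neighborhoods in $S$ of the form
$$
\{ |\rho| \leq r_{\alpha}, \ 0 \leq t \leq l \} \ \mbox{with metric} \ d\rho^{2} + \cosh^{2} \rho \, dt^{2}; \quad \sinh r_{\alpha} = 1/\sinh l.
$$
We call these {\it necks}. Each end of a neck has length $l \coth l \in [1,2]$, and we call its midpoint a {\it mouth}. We regard the universal cover of $S$ as a convex subset of ${\mathbb H}^{2}$.

\begin{itemize}

\item[(a)]
A closed geodesic which meets $\alpha$ crosses the whole neck, since $f = \sinh \rho$ satisfies $f'' = f$ along it. A crossing has length between $2r_{\alpha}$ and $2r_{\alpha}+2$. A segment which enters and leaves a neck through the same end has length $\leq 2$.

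\item[(b)]
A ball of radius $R$ in ${\mathbb H}^{2}$ contains at most $Ce^{R}$ lifts of mouths, counting all the mouths together. Indeed, the regions $r_{\alpha} - 1 \leq \pm \rho \leq r_{\alpha}$ have disjoint lifts, of area $\geq c$ and diameter $\leq C$.

\item[(c)]
$\ell(\partial S) \leq 4 \sum_{\alpha} r_{\alpha} + Cm$. To see this, take two lifted boundary lines at distance $l$. A point on one of them at distance $\rho$ from the common perpendicular has distance ${\rm arcsinh} (\sinh l \cosh \rho)$ from the other. Hence a boundary point outside the necks has distance $\geq 1/10$ from every other lifted boundary line. The inward normals of length $1/30$ at such points are therefore disjoint, and the area of $S$ is $2\pi m$.

\end{itemize}

{\it Proof of Proposition 4.1.}
(1) The first bound follows from (2.1) for $DS$. For the second, it is enough to show that
\begin{equation}
\sum_{\gamma \in {\mathcal P}(S), \ \ell_{\gamma} \leq R} \ell_{\gamma} \leq C m e^{R}, \tag{4.2}
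\end{equation}
because then $v_{S} \leq Cm \sum_{R \geq 1} e^{-R/L}/R \leq Cm \log L$.

A primitive closed geodesic on $DS$ shorter than $\min (\ep, 1/5)$ must cross $\partial S$. It then meets its mirror image and so equals it, hence is the double of an arc $\alpha$. Thus the injectivity radius of $DS$ is $\geq c$ outside the necks. By (a), we can choose $Cm$ balls of radius $3$ in $S$ which cover every closed geodesic apart from its crossings of necks.

A passage of $\gamma$ through one of these balls gives a covering transformation which moves a fixed lift of the center by at most $R+6$. Different passages give different transformations, and there are at most $Ce^{R}$ of them. Similarly, a crossing of the neck of $\alpha$ by $\gamma$ is determined by the homotopy class of the rest of $\gamma$. This is a path between the two mouths of length $\leq R - 2r_{\alpha} + 2$. By (b), these crossings have total length at most $C(2r_{\alpha}+2) e^{R-2r_{\alpha}} \leq Ce^{R}$. Summing over the balls and necks, we get (4.2).

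(2) If $F$ fills $S$, then every $\alpha$ is met by a member of $F$. Choose one crossing for each $\alpha$, let $F_{0} \subset F$ consist of the geodesics so used, and orient them. For each $\alpha$, record:
\begin{itemize}
\item the direction of the chosen crossing;
\item the homotopy class of the path from its exit mouth to the entrance mouth of the next chosen crossing on the same geodesic.
\end{itemize}
These data determine $F_{0}$. If $t_{\alpha}$ denotes the length of the geodesic path in the recorded class, then by (a),
$$
\sum_{\gamma \in F_{0}} \ell_{\gamma} \geq \sum_{\alpha} \left( 2 r_{\alpha} + t_{\alpha} - 2 \right).
$$
By (b), the sum of $e^{-s t_{\alpha}}$ over all classes of paths from a given mouth to an arbitrary mouth is at most $C/(s-1) = CL$. Since this sum includes the choice of the next neck, there is no further factor for the order in which the necks are visited. As $|F_{0}| \leq 3m$, we obtain from (c) that
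$$
\sum_{F_{0}} v(F_{0}) \leq (CL)^{3m} e^{-2s \sum_{\alpha} r_{\alpha}} \leq (CL)^{3m} e^{-s \ell(\partial S)/2}.
$$
The sum over the choices of $F - F_{0}$ is at most $\sum_{j \leq k} v_{S}^{j}/j!$.
\ $\square$

\sect{5. Exponential moments}

5.1. \
Call a finite set $F \subset {\mathcal P}(X)$ {\it plain} if it consists of disjoint simple geodesics whose complement is connected. By (V1)--(V3), for every $n$ and every $v \geq 0$,
\begin{equation}
\E \sum_{F \ {\rm plain}, \ |F| = n} v(F) \leq \left( 1 + \frac{C}{g} \right) \frac{1}{n!} \left( \int v \, d\nu \right)^{n}. \tag{5.1}
\end{equation}
Note that (4.1) implies $\int v \, d\nu \leq C \log L$.
\vspace{2ex}

{\bf Proposition 5.1.}
\begin{it}
There is $B = B(\ep, K)$ such that, if $v$ satisfies {\rm (4.1)} and vanishes for $x > L^{2}$, then
$$
\E \Bigg( \one_{\ep} \sum_{\substack{F \ {\rm not \ plain} \\ |F| \leq g/L^{B}}} v(F) \Bigg) \leq \frac{L^{B}}{g}, \qquad
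\E \sum_{\substack{F \ {\rm not \ plain} \\ |F| \leq 2}} v(F) \leq \frac{L^{B}}{g}.
$$
\end{it}

{\it Proof.}
We take $B \geq 8$, and the constants $C$ in this proof are independent of $B$.

Each connected component of the union of $F$ either is a simple closed geodesic, or fills a subsurface with geodesic boundary (cf. [WX]). The interiors of these subsurfaces are embedded, and are disjoint from each other and from the simple components. The simple components and the boundaries of the subsurfaces form a decomposition, of which the subsurfaces are pieces. We call these pieces {\it filled}.

By the isoperimetric inequality for disks and annuli, the area of a filled piece is at most twice the length of the geodesics filling it. Hence the total size $m^{*}$ of the filled pieces and the number $n$ of curves satisfy
\begin{equation}
m^{*}, \, n \leq 4 |F| L^{2} \leq 4g/L^{B-2}. \tag{5.2}
\end{equation}
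In particular, if $F$ is not plain, then $m = m(\tau) \geq 1$ for its decomposition.

Fix the decomposition and its filled pieces, and sum $v(F)$ over the corresponding sets $F$. A curve of length $x$ contributes at most $1+K$ if it bounds a filled piece, and $v(x)$ otherwise. In both cases of the assertion, Proposition 4.1 shows that a filled piece $S$ of size $m_{i}$ contributes at most $L^{Cm_{i}} e^{-s\ell(\partial S)/2}$.

Now drop $\one_{\ep}$ and apply (V1). Use the second bound of (3.1) for the filled pieces, and the first for the others. Apart from the factor $L^{Cm^{*}} W(\tau)$, the integral splits into a product over the curves. A side on a filled piece carries $e^{-x/2 - x/4L}$, and any other side carries $\sinh (x/2)/(x/2) \leq e^{x/2}$. Thus a curve which bounds a filled piece gives at most
$$
C \int_{0}^{\infty} x e^{-x/4L} dx \leq CL^{2},
$$
and any other curve gives $2 \int v \, d\nu \leq C \log L$.

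Put $m_{1} = g/L^{B/2}$, and suppose first that $m \leq m_{1}$. Then the largest piece is not filled, so $m^{*} \leq m$. There are at most $2^{m}$ choices of filled pieces, and at most $3m$ curves which are not free. If $n'$ curves are not free and $j$ are free, we list the free ones last and divide by $2^{n'+j} n'! \, j!$. Deleting the free curves does not change $W(\tau)$, and the sum over $j$ gives $\exp ( \int v \, d\nu ) \leq L^{C}$. By Proposition 3.1 (1), the total is at most
$$
\sum_{1 \leq m \leq m_{1}} \left( \frac{L^{C} m}{g} \right)^{m} \leq \frac{2L^{C}}{g},
$$
provided that $B \geq 2C+2$.

For $m > m_{1}$, we use (5.2) and Proposition 3.1 (2). The total is then at most
$$
\exp \left( C g (\log g)/L^{B-2} \right) 2^{-m_{1}} \leq 1/g. \quad \square
$$

{\bf Corollary 5.2.}
\begin{it}
For $v$ as in Proposition 5.1,
$$
\E \left( \Sigma(v) - \int v \, d\nu \right)^{2} \leq \int v^{2} d\nu + \frac{L^{C}}{g}.
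$$
\end{it}

{\it Proof.}
Put $\Lambda = \int v \, d\nu$. Counting only simple nonseparating geodesics, we have $\E \Sigma(v) \geq (1 - CL^{4}/g) \Lambda$ by (V1), (V3) and (V4). Since $\Sigma(v)^{2} = \Sigma(v^{2}) + 2 \sum_{|F|=2} v(F)$, (5.1) and Proposition 5.1 give $\E \Sigma(v)^{2} \leq \int v^{2} d\nu + \Lambda^{2} + L^{C}/g$.
\ $\square$
\vspace{2ex}

5.2. \
The next estimate is the main step toward the negative moments of $Z_{1}$.
\vspace{2ex}

{\bf Proposition 5.3.}
\begin{it}
If $0 \leq u \leq K w_{L}$, then
$$
\E \left( \one_{\ep} \, e^{\Sigma(u)} \right) \leq C \exp \left( \int_{\ep}^{\infty} u \, d\nu \right).
$$
\end{it}

{\it Proof.}
By (2.1) and Proposition 2.2 (1), the geodesics longer than $L^{2}$ contribute $O(gLe^{-L})$ to $\Sigma(u)$. So we may assume that $u$ is supported on $[\ep, L^{2}]$. Then $v = e^{u}-1$ satisfies (4.1) with another constant, and $\int v \, d\nu = \int u \, d\nu + O(1)$. Take $B$ as in Proposition 5.1 for this $v$, and put $Y = \Sigma(w_{L})$.

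Suppose first that $Y \leq g/L^{B+1}$. We have $e^{\Sigma(u)} = \sum_{F} v(F)$, where $F$ runs over all finite subsets of ${\mathcal P}(X)$. For the probability weights $e^{-\Sigma(u)} v(F)$, the mean of $|F|$ is $\Sigma(1-e^{-u}) \leq KY \leq g/(2L^{B})$. By Markov's inequality,
$$
e^{\Sigma(u)} \leq 2 \sum_{|F| \leq g/L^{B}} v(F).
$$
Hence (5.1) and Proposition 5.1 give the required bound on this event.

Suppose next that $X \in {\mathfrak M}_{g}^{\ep}$ and $Y > g/L^{B+1}$. Put $T = 8(B+3) \log L$. Since $\Theta$ is decreasing, the trace formula gives
$$
Y \leq \Sigma(w_{T}) + \Theta(T) \log L, \qquad
\Theta(T) \log 2 \leq \int_{T/2}^{T} \Theta(t) \frac{dt}{t} \leq \Sigma(w_{T}) + g e^{-T/8}.
$$
The geodesics longer than $T^{2}$ contribute $O(gTe^{-T})$ to $\Sigma(w_{T})$.

Choose a largest family of disjoint simple closed geodesics of length $\leq T^{2}$, and let $N$ be its cardinality. The image of any closed geodesic of length $\leq T^{2}$ contains an essential simple loop. By maximality, this loop either meets the family or is homotopic to one of its members. In the latter case it comes within distance $\rho$ of that member, where $\ep \cosh \rho = T^{2}$. The $\rho$-neighborhood of the family is covered by $CNT^{4}$ unit balls, and each ball meets at most $Ce^{R}$ closed geodesics of length $\leq R$. Hence the geodesics of length $\leq T^{2}$ contribute at most $CNT^{5}$ to $\Sigma(w_{T})$.

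It follows that $Y \leq CNT^{6} + g/L^{B+2}$. On the present event, this implies
$$
Y \leq CNT^{6}, \qquad N \geq g/L^{B+2}.
$$
For $n \geq g/L^{B+2}$, we have by (V1), (3.1) and Proposition 3.1 (3),
$$
\PP (N \geq n) \leq \left( T^{4} e^{T^{2}} \right)^{n} g^{3/2} \left( \frac{Cg}{n} \right)^{n} n^{-n/3} \leq g^{-n/4},
$$
since $T = O(\log \log g)$. Therefore this event contributes at most $\sum_{n \geq 1} e^{CnT^{6}} g^{-n/4} = o(1)$.
\ $\square$
\vspace{2ex}

5.3. \
It remains to treat the term $E_{L}$, which comes from small eigenvalues.
\vspace{2ex}

{\bf Proposition 5.4.}
\begin{it}
For every $p > 0$, $\E \left( \one_{\ep} ( e^{p E_{L}} - 1 ) \right) \to 0$.
\end{it}
\vspace{2ex}

{\it Proof.}
Let $X \in {\mathfrak M}_{g}^{\ep}$. Put $\delta = (\log g)^{-3}$, and let $J$ be the number of eigenvalues in $(0, \delta^{2}]$. We have $\Theta(1) \leq Cg$ by (2.1), and $\kappa_{1} \geq c/g^{2}$ by Cheeger's inequality. As $\delta^{2} L = (\log g)^{6}$,
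$$
E_{L} \leq CJ \log g + o(1)
$$
uniformly in $X$. Thus it is enough to show that
\begin{equation}
\PP \left( X \in {\mathfrak M}_{g}^{\ep}, \ J \geq j \right) \leq C e^{-cj/\delta} \quad (j \geq 1). \tag{5.3}
\end{equation}

Triangulate $X$ with sides and angles bounded above and below in terms of $\ep$. By cutting a spanning tree of the dual graph, divide $X$ into connected cells, each consisting of between $R$ and $3R$ triangles. Let $\bar{f}$ denote the function obtained by averaging $f$ on each cell. The Poincar\'{e} inequality on the cells gives $\| f - \bar{f} \| \leq CR \| \nabla f \|$ in $L^{2}$. We choose $R \asymp 1/\delta$ such that
$$
\| f - \bar{f} \| \leq \| f \|/10
$$
for all $f$ in the span of the $J$ eigenfunctions.

Suppose that $J \geq 1$. In this span, the condition $|\bar{f}| \leq 1$ defines a bounded polytope. Take $f$ to be a vertex. Then $|\bar{f}| = 1$ on at least $J$ cells, so $\| f \|^{2} \geq cJ/\delta$. Let $f_{0}$ be a median of $f$. Since $f$ has mean $0$ and $\| f \| \leq (10/9) \| \bar{f} \|$, we have $\| f - f_{0} \| \geq \| f \|$ and $|f_{0}| \leq 2$. Truncating $f - f_{0}$ to $[-3,3]$ changes it pointwise by at most $|f - \bar{f}|$. Hence the positive or the negative part of the truncation is a function $\phi$ which is nonzero on at most half of $X$ and satisfies
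$$
0 \leq \phi \leq 3, \quad \| \phi \|^{2} \geq \frac{2}{5} \| f \|^{2}, \quad \int_{X} | \nabla (\phi^{2}) | \leq 4 \delta \| \phi \|^{2}.
$$
The sets $\{ \phi^{2} > t \}$ $(0<t<9)$ of area less than $\| \phi \|^{2}/18$ account for at most half of $\int \phi^{2}$. By the coarea formula, one of the others is a smooth domain $U$ with
$$
cJ/\delta \leq {\rm Area}(U) \leq {\rm Area}(X)/2, \qquad \ell(\partial U) \leq 9 \delta \, {\rm Area}(U).
$$

Contract the inessential components of $\partial U$, and move the others to their geodesic representatives. This can be done by sweeping out area at most $\ell(\partial U)$. We obtain a decomposition of total length $\leq \ell(\partial U)$, and the characteristic function of $U$ is within $\ell(\partial U)$ in $L^{1}$ of an integer-valued function which is constant on each piece. Hence the area outside the largest piece is at least ${\rm Area}(U) - \ell(\partial U)$.

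So this decomposition has $m = m(\tau) \geq cJ/\delta$. Its total length is at most $C \delta m$, and therefore it has at most $C \delta m$ curves. By (V1), (3.1) and Proposition 3.1 (2), the expected number of such decompositions with given $m$ is at most $e^{C \delta m \log g} 2^{-m} \leq 2^{-m/2}$. Summing over $m \geq cj/\delta$, we obtain (5.3).
\ $\square$

\sect{6. Product formula in large genus}

For the Poisson process ${\mathcal X}$, put
$$
{\mathcal Z}_{1} = \lim_{T \to \infty} e^{\gamma_{0}} T \prod_{x \in {\mathcal X}, \, x \leq T} \zeta_{1}(x), \qquad
{\mathcal Z}_{k} = \prod_{x \in {\mathcal X}} \zeta_{k}(x) \quad (k>1).
$$
The first limit exists and is positive almost surely, because $- \log \zeta_{1} \, d\nu = (1 + O(e^{-x})) dx/x$ for $x \geq 1$ and $\int_{1}^{\infty} (\log \zeta_{1})^{2} d\nu < \infty$.
\vspace{2ex}

{\bf Theorem 6.1.}
\begin{it}

{\rm (1)} Under $\PP$, the primitive length spectrum and any finite number of the $Z_{k}$ converge jointly in law to ${\mathcal X}$ and the ${\mathcal Z}_{k}$.

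{\rm (2)} For every $\ep > 0$, $k \geq 1$ and $p \in {\mathbb R}$, $\E ( \one_{\ep} Z_{k}^{p} )$ is bounded as $g \to \infty$.
\end{it}
\vspace{2ex}

{\it Proof.}
For $1 \leq T \leq L$, let $v_{T}$ be the restriction of $w_{L}$ to $(T, L^{2}]$, and put $\xi_{T} = \Sigma(v_{T}) - \int v_{T} d\nu$. By Corollary 5.2, uniformly in $T$,
\begin{equation}
\E \, \xi_{T}^{2} \leq C e^{-T} + L^{C}/g. \tag{6.1}
\end{equation}
Lengths above $L^{2}$ are negligible by (2.1). Hence by Proposition 2.2, uniformly in $T$ and $X$,
\begin{equation}
- \log Z_{1} = \sum_{\ell_{\gamma} \leq T} w_{L}(\ell_{\gamma}) - \log \left( e^{\gamma_{0}} T \right) + \xi_{T} + E_{L} + O(e^{-T}) + o(1). \tag{6.2}
\end{equation}

(1) By (V5), $\lim_{g} \PP({\mathfrak M}_{g}^{\ep})$ tends to $1$ as $\ep \to 0$. Hence $E_{L} \to 0$ in probability by Proposition 5.4. For $k>1$, (2.1) and Corollary 5.2 show that the geodesics longer than $T$ contribute $O(e^{-T}) + o(1)$ to $\log Z_{k}$ in the $L^{2}$-norm. Now fix $T$ and let $g \to \infty$, using (V5) and $w_{L} \to - \log \zeta_{1}$. Then let $T \to \infty$, using (6.1) and (6.2).

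(2) Let $p>0$. If $k>1$, then $Z_{k}^{p} \leq 1$. For $Z_{k}^{-p}$, apply Proposition 5.3 to the restriction $u$ of $-p \log \zeta_{k}$ to $[\ep, L/2]$. This satisfies $u \leq Kw_{L}$ by Proposition 2.2 (1), and $\int u \, d\nu = O(1)$. The longer geodesics contribute $O(ge^{-L/2})$ to $\log Z_{k}$.

By Proposition 2.2 (3), $Z_{1}^{-p} \leq C L^{-p} e^{p \Sigma(w_{L})} e^{pE_{L}}$. Propositions 5.3 and 2.2 (2) give $\E ( \one_{\ep} e^{2p \Sigma(w_{L})} ) \leq C L^{2p}$. Hence the bound for $Z_{1}^{-p}$ follows from Proposition 5.4 and the Cauchy--Schwarz inequality.

Finally, (6.2) gives $Z_{1} \leq CT e^{-\xi_{T}}$. By (6.1),
$$
\PP ( Z_{1} > CT ) \leq Ce^{-T} + L^{C}/g \quad (1 \leq T \leq L).
$$
Since $Z_{1} \leq CL$ always holds by Proposition 2.2 (3), $\E Z_{1}^{p}$ is bounded.
\ $\square$
\vspace{2ex}

{\bf Corollary 6.2.}
\begin{it}
For $k>1$, $a_{k} b_{k}^{g} (g-1)^{d_{k}} \| \mu_{g;k} \|^{2}$ converges in law to ${\mathcal Z}_{1}^{d_{k}}/{\mathcal Z}_{k}$. Every real moment of it over ${\mathfrak M}_{g}^{\ep}$ converges to the corresponding moment of the limit over the event ${\mathcal X} \cap (0,\ep) = \emptyset$.
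\end{it}
\vspace{2ex}

{\it Proof.}
Combine Proposition 2.1 and Theorem 6.1 (1). By Theorem 6.1 (2) and H\"{o}lder's inequality, $\one_{\ep}$ times any finite product of real powers of the $Z_{k}$ is uniformly integrable.
\ $\square$

\sect{7. Growth of the string partition function}

7.1. \
Let $A(\ep)$ be as in the introduction, and $a, b$ be as in Proposition 2.1.
\vspace{2ex}

{\bf Theorem 7.1.}
\begin{it}
For every $\ep>0$, we have $0 < A(\ep) < \infty$ and
$$
\lim_{g \to \infty} \frac{1}{V_{g}} \int_{{\mathfrak M}_{g}^{\ep}} \frac{Z(2)}{Z'(1)^{13}} \, dX = A(\ep).
$$
Consequently $\Pi_{g}(\ep) \sim c A(\ep) \beta^{g} \, \Gamma(2g+21/2)$, where $\beta = (4\pi^{2})^{2} b$ and $c>0$ is independent of $\ep$.
\end{it}
\vspace{2ex}

{\it Proof.}
With $q = e^{-x}$, we have
$$
\frac{\zeta_{2}(x)}{\zeta_{1}(x)^{13}} = \frac{1}{(1-q)^{2}} \prod_{m=1}^{\infty} (1-q^{m})^{-24}, \qquad d\nu = \frac{(1-q)^{2}}{2q} \frac{dx}{x},
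$$
and hence
\begin{equation}
\frac{\zeta_{2}(x)}{\zeta_{1}(x)^{13}} \, d\nu = \frac{dx}{2x \Delta(x)}. \tag{7.1}
\end{equation}
As $1/\Delta(x) = e^{x} + 24 + O(e^{-x})$, the difference between (7.1) and $d\nu$ is $(13 + O(e^{-x})) dx/x$. Thus the limit defining $A(\ep)$ exists and is positive.

Let $f \geq 0$ be continuous with compact support. By Theorem 6.1 and uniform integrability,
$$
\E \left( \one_{\ep} \frac{Z_{2}}{Z_{1}^{13}} e^{-\Sigma(f)} \right) \longrightarrow
{\mathbb E} \left( \one_{{\mathcal X} \cap (0,\ep) = \emptyset} \, \frac{{\mathcal Z}_{2}}{{\mathcal Z}_{1}^{13}} \prod_{x \in {\mathcal X}} e^{-f(x)} \right).
$$
If the products on the right are truncated at $T$, then by the exponential formula for Poisson processes the expectation is
$$
\left( e^{\gamma_{0}} T \right)^{-13} \exp \int_{0}^{T} \left( \one_{x \geq \ep} \, e^{-f} \frac{\zeta_{2}}{\zeta_{1}^{13}} - 1 \right) d\nu.
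$$
The same formula with all exponents doubled shows that the truncated products are bounded in $L^{2}$. So we may let $T \to \infty$, and by (7.1),
\begin{equation}
\lim_{g \to \infty} \E \left( \one_{\ep} \frac{Z_{2}}{Z_{1}^{13}} e^{-\Sigma(f)} \right)
= A(\ep) \exp \int_{\ep}^{\infty} \left( e^{-f(x)} - 1 \right) \frac{dx}{2x \Delta(x)}. \tag{7.2}
\end{equation}
The case $f=0$ is the first assertion. The second follows from Proposition 2.1 and (V3), because $(g-1)^{13} g^{-1/2} (2g-3)! \sim 2^{-25/2} \, \Gamma(2g+21/2)$.
\ $\square$
\vspace{2ex}

{\it Remark.}
The Borel transform $\sum_{g} \Pi_{g}(\ep) t^{2g}/(2g)!$ therefore has radius of convergence $\beta^{-1/2}$, independently of the cutoff. As $t \uparrow \beta^{-1/2}$, it is asymptotic to an absolute constant times $A(\ep) (\beta^{-1/2} - t)^{-21/2}$.
\vspace{2ex}

7.2. \
We can also describe the surfaces which carry the string measure. Let ${\mathbb Q}_{g}$ be the probability measure $d\Pi_{g}/\Pi_{g}(\ep)$ on ${\mathfrak M}_{g}^{\ep}$.
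\vspace{2ex}

{\bf Theorem 7.2.}
\begin{it}

{\rm (1)} Under ${\mathbb Q}_{g}$, the lengths $\ell_{\gamma}$ $(\gamma \in {\mathcal P}(X))$ converge in law to the Poisson process on $[\ep, \infty)$ with intensity $dx/(2x\Delta(x))$.

{\rm (2)} For measurable sets $U_{g} \subset {\mathfrak M}_{g}^{\ep}$, ${\mathbb Q}_{g}(U_{g}) \to 0$ if and only if $\PP(U_{g}) \to 0$.

{\rm (3)} For every $\delta>0$, ${\mathbb Q}_{g} ( \kappa_{1} \geq 1/4 - \delta ) \to 1$.
\end{it}
\vspace{2ex}

{\it Proof.}
Dividing (7.2) by its value at $f=0$, we obtain the Laplace functional of the process in (1). By Theorems 6.1 (2) and 7.1, the density $d{\mathbb Q}_{g}/d\PP$ and its reciprocal are bounded in $L^{2}({\mathfrak M}_{g}^{\ep}, \PP)$. Hence (2) follows from the Cauchy--Schwarz inequality. Assertion (3) follows from (2) and the theorem of Anantharaman--Monk [AM] that $\PP ( \kappa_{1} \geq 1/4 - \delta ) \to 1$.
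\ $\square$

\sect{References}

\begin{itemize}

\item[{[AM]}]
N. Anantharaman and L. Monk, Friedman--Ramanujan functions in random hyperbolic geometry and application to spectral gaps II, arXiv:2502.12268.

\item[{[B]}]
P. Buser, Geometry and spectra of compact Riemann surfaces, Progr. Math., Vol. 106, Birkh\"{a}user, 1992.

\item[{[BK]}]
A. A. Belavin and V. G. Knizhnik, Algebraic geometry and the geometry of quantum strings, Phys. Lett. B {\bf 168} (1986) 201--206.

\item[{[BM]}]
A. A. Beilinson and Yu. I. Manin, The Mumford form and the Polyakov measure in string theory, Comm. Math. Phys. {\bf 107} (1986) 359--376.

\item[{[D]}]
P. Deligne, Le d\'{e}terminant de la cohomologie, Contemp. Math. {\bf 67} (1987) 93--177.

\item[{[DP]}]
E. D'Hoker and D. H. Phong, On determinants of Laplacians on Riemann surfaces, Comm. Math. Phys. {\bf 104} (1986) 537--545.

\item[{[GP]}]
D. J. Gross and V. Periwal, String perturbation theory diverges, Phys. Rev. Lett. {\bf 60} (1988) 2105--2108.

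\item[{[GS]}]
H. Gillet and C. Soul\'{e}, An arithmetic Riemann--Roch theorem, Invent. Math. {\bf 110} (1992) 473--543.

\item[{[HW]}]
Y. He and Y. Wu, Averages of determinants of Laplacians over moduli spaces for large genus, arXiv preprint (2024).

\item[{[I]}]
T. Ichikawa, A product formula of Mumford forms, and the rationality of Ruelle zeta values for Schottky groups, arXiv preprint (2014).

\item[{[Mi1]}]
M. Mirzakhani, Simple geodesics and Weil--Petersson volumes of moduli spaces of bordered Riemann surfaces, Invent. Math. {\bf 167} (2007) 179--222.

\item[{[Mi2]}]
M. Mirzakhani, Growth of Weil--Petersson volumes and random hyperbolic surfaces of large genus, J. Differential Geom. {\bf 94} (2013) 267--300.

\item[{[MP]}]
M. Mirzakhani and B. Petri, Lengths of closed geodesics on random surfaces of large genus, Comment. Math. Helv. {\bf 94} (2019) 869--889.

\item[{[MT]}]
A. McIntyre and L. A. Takhtajan, Holomorphic factorization of determinants of Laplacians on Riemann surfaces and a higher genus generalization of Kronecker's first limit formula, Geom. Funct. Anal. {\bf 16} (2006) 1291--1323.

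\item[{[Mu]}]
D. Mumford, Stability of projective varieties, Enseign. Math. {\bf 23} (1977) 39--110.

\item[{[MZ]}]
M. Mirzakhani and P. Zograf, Towards large genus asymptotics of intersection numbers on moduli spaces of curves, Geom. Funct. Anal. {\bf 25} (2015) 1258--1289.

\item[{[N]}]
F. Naud, Determinants of Laplacians on random hyperbolic surfaces, J. Anal. Math. {\bf 151} (2023) 265--291.

\item[{[NWX]}]
X. Nie, Y. Wu and Y. Xue, Large genus asymptotics for lengths of separating closed geodesics on random surfaces, J. Topol. {\bf 16} (2023) 106--175.

\item[{[P]}]
J. Polchinski, Combinatorics of boundaries in string theory, Phys. Rev. D {\bf 50} (1994) R6041--R6045.

\item[{[Sa]}]
P. Sarnak, Determinants of Laplacians, Comm. Math. Phys. {\bf 110} (1987) 113--120.

\item[{[Sh]}]
S. H. Shenker, The strength of nonperturbative effects in string theory, in: Random surfaces and quantum gravity (Carg\`{e}se, 1990), Plenum, 1991, pp. 191--200.

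\item[{[WX]}]
Y. Wu and Y. Xue, Random hyperbolic surfaces of large genus have first eigenvalues greater than $3/16 - \epsilon$, Geom. Funct. Anal. {\bf 32} (2022) 340--410.

\end{itemize}

\end{document}
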